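# Global entropy solutions of the complete Euler system on the line with large BV data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complete Euler system of a polytropic gas with $1<\gamma<3$ on the real line. The initial data are bounded away from vacuum and have finite, arbitrarily large total variation. We prove that a global entropy solution, bounded and vacuum-free on every finite time interval, exists if and only if no jump of the data opens a vacuum. The solutions conserve mass, momentum and total energy locally and satisfy all renormalized entropy inequalities. If a jump of the data emits a shock, there are infinitely many of them.

## 1. Introduction

We consider a gas with density $\varrho$, velocity $u$ and pressure $p$ in $(0,\infty)\times\mathbb R$. Its total energy is $\mathcal E=\frac12\varrho u^2+\frac p{\gamma-1}$ and its entropy is $s=\frac1{\gamma-1}\log(p\varrho^{-\gamma})$.

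- **Conservation of mass:** $\varrho_t+(\varrho u)_x=0$.
- **Conservation of momentum:** $(\varrho u)_t+(\varrho u^2+p)_x=0$.
- **Conservation of energy:** $\mathcal E_t+((\mathcal E+p)u)_x=0$.
- **Entropy inequality:** $(\varrho F(s))_t+(\varrho uF(s))_x\ge0$ for every continuous nondecreasing $F$.

Glimm [15] solved the Cauchy problem for data of small total variation. Liu [22] and Temple [26] allowed large variation when $\gamma-1$ is correspondingly small. Temple and Young [27] obtained long-time solutions of small amplitude, and Schochet [24] obtained short-time solutions for large data. For the isentropic system, compensated compactness gives global solutions for large data, see DiPerna [12] and Lions, Perthame and Souganidis [21]. To our knowledge, global existence for large data has remained open for the complete system. Even for classical solutions, the density lower bounds of Chen, Pan and Zhu [5] and Chen [4] require a differentiable entropy.

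One would like to obtain solutions as limits of approximations. Feireisl and Hofmanová [14], and Chaudhuri [3] for the complete system, showed that in the whole space such a limit can be a weak solution only if the convergence is strong. These theorems leave open whether any approximation converges strongly, and whether a solution exists at all. The latter question is the first open problem in Feireisl's survey [13].

In several dimensions, the convex integration method of De Lellis and Székelyhidi [11] produces solutions without a compactness theorem. Chiodaroli, De Lellis and Kreml [8] replaced shocks by turbulent fans. Chen, Vasseur and Yu [6] obtained global isentropic solutions for a dense set of data by regularizing dissipative solutions, see also Boutros and Markfelder [1]. We use the ideas of both [8] and [6].

In one dimension, the corresponding differential inclusion was proposed by Kirchheim, Müller and Šverák [17]. Several finite configurations were excluded in [16, 19, 23]. Chen, Vasseur and Yu [7] constructed non-unique continuous solutions of certain $2\times2$ systems, and Krupa [18] recently constructed non-unique entropy solutions in the isentropic setting. These works do not address existence for prescribed general data.

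Our goal is to settle global existence for $BV$ data in the class of bounded vacuum-free solutions. There are three ingredients. First, we compute the relaxation of the one-dimensional system and find that it places no restriction on the energy flux. Second, we show that the energy which a single shock would turn into heat suffices to continue the flow forever. Third, we prove that neither blow-up nor vacuum occurs before the first shock, even if the entropy is merely $BV$.

The solutions obtained by convex integration are not claimed to have bounded variation or to be vanishing viscosity limits. The range $\gamma\ge3$ is not treated.

The paper is arranged as follows.

1. Section 2 fixes the notation and the notion of solution.
2. Section 3 introduces the relaxed problem and states the theorems.
3. Section 4 contains the convex integration and a local existence result.
4. Section 5 treats data which emit a shock.
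5. Section 6 treats the flow before the first shock and concludes the proof.

## 2. Preliminaries

### 2.1 Notation

Throughout, $1<\gamma<3$. With the mass coordinate $dy=\varrho\,dx-\varrho u\,dt$ and $v=1/\varrho$, the system for $U=(v,u,p)$ reads
$$v_t=u_y,\qquad u_t=-p_y,\qquad E_t=-(pu)_y,\qquad E=\frac{u^2}2+\frac{pv}{\gamma-1}.\tag{2.1}$$
We set
$$\kappa=pv^\gamma,\quad c=\sqrt{\gamma p/v},\quad \theta=\frac{\gamma-1}{2\gamma},\quad \nu=1-\theta,\quad k=\frac{2\sqrt\gamma}{\gamma-1}\kappa^{\frac1{2\gamma}},\quad w_\pm=kp^\theta\pm u .$$
Then $c=p^\nu/(\theta k)$. At fixed $\kappa$ we have $\partial_pv=-c^{-2}$ and $\partial_p(kp^\theta)=1/c$.

A function is of **class $\mathcal B$** if it is bounded, continuous at almost every point, of uniformly bounded variation in space, and satisfies $\|f(t)-f(t')\|_{L^1}\le C|t-t'|$. When $u$ and $\log v$ are bounded, the change between $x$ and $y$ is bi-Lipschitz and preserves this class.

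### 2.2 Definition of the entropy solution

**Definition 2.1.** $U$ is an *entropy solution* with data $U_0$ if the following hold.

- **Bounds:** $u$, $\log v$ and $\log p$ are bounded on each strip $[0,T]\times\mathbb R$.
- **Conservation laws:** (2.1) holds in distributions, with initial values $v_0,u_0,E_0$.
- **Entropy inequality:** $\kappa$ is nondecreasing in $t$, and $\kappa\ge\kappa_0$.

By Wagner [28], such solutions correspond exactly to the weak solutions of the Eulerian system of Section 1 with the same bounds.

### 2.3 Jumps and relative energy

The Riemann problem with states $U_l,U_r$ has a vacuum-free self-similar solution made of Lax waves exactly when
$$w_+(U_l)+w_-(U_r)>0,\tag{2.2}$$
see [25, Chapter 18]. We call a jump *dissipative* if (2.2) holds and this solution contains a shock. Every jump with $u_r<u_l$ is dissipative, because $u$ increases through rarefactions and is continuous across contacts.

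For an entropy solution of class $\mathcal B$ and almost every $t$, each jump of $U(t)$ is a single shock or contact. If there are no shocks, the $BV$ chain rule gives $\kappa_t=0$, and $(u,p)(\cdot,y)$ is continuous for almost every $y$. These are standard consequences of the structure of $BV$ functions [9].

Let $\tilde u,\tilde p$ be locally Lipschitz, with $\tilde u_t+\tilde p_y=0$ and $\tilde p\tilde v^\gamma=\tilde\kappa(y)$. Put
$$\mathfrak e=\tfrac12(u-\tilde u)^2+\frac{pv-\tilde p\tilde v}{\gamma-1}+\tilde p(v-\tilde v).$$
Then (2.1) gives
$$\mathfrak e_t+\big((p-\tilde p)(u-\tilde u)\big)_y=-\tilde v_t\big[p-\tilde p+\tilde c^2(v-\tilde v)\big]-(\tilde u_y-\tilde v_t)(p-\tilde p).\tag{2.3}$$
By Gronwall's lemma on trapezoids, two solutions with the same data and the same $\kappa(y)$ coincide if one of them has Lipschitz velocity and pressure.

## 3. Relaxed problem and main theorems

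### 3.1 Relaxed problem

For $z=(v,u,p,E,Q)$ consider the linear system
$$v_t=u_y,\qquad u_t=-p_y,\qquad E_t=-Q_y.\tag{3.1}$$
Its solutions are locally of the form $\mathcal L(\phi,\psi)=(\phi_{yy},\phi_{ty},-\phi_{tt},\psi_y,-\psi_t)$. Define $I$ and $q$ by
$$E=\frac{u^2+pv}2+\beta I,\qquad Q=pu+q,\qquad \beta=\frac{3-\gamma}{2(\gamma-1)}>0 .$$
In the region $v,p>0$ put
$$K_\kappa=\{p=\kappa v^{-\gamma},\ I=pv,\ q=0\},\qquad \mathcal H_\kappa=\{\kappa v^{1-\gamma}<I<\kappa^{1/\gamma}p^{1-1/\gamma}\}.$$
Thus (2.1) is (3.1) together with $z\in K_\kappa$. We write $E_-(U,\kappa)$ and $E_+(U,\kappa)$ for the values of $E$ at the two bounds for $I$. Note that $E_+-E_-$ has the sign of $p-\kappa v^{-\gamma}$.

**Definition 3.1.** A *subsolution* on $[0,T]$ consists of a bounded solution $z$ of (3.1) with initial values $v_0,u_0,E_0$, a function $\kappa\ge\kappa_0$ nondecreasing in $t$, and a bounded open set $\Omega\subset(0,T)\times\mathbb R$, such that:

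- $\log v,u,\log p,E,\kappa$ are of class $\mathcal B$;
- $z\in K_\kappa$ almost everywhere outside $\Omega$;
- on $\Omega$, the pair $(z,\kappa)$ ranges in a compact subset of $\{(z,\kappa):z\in\mathcal H_\kappa\}$.

### 3.2 Hypothesis on the initial data

We assume
$$U_0\in BV(\mathbb R),\qquad \inf v_0>0,\qquad\inf p_0>0.\tag{3.2}$$
We call $U_0$ *admissible* if, in addition, every jump satisfies (2.2). In Eulerian terms, with the sound speed $a_0=\sqrt{\gamma p_0/\varrho_0}$, this means
$$u_0(x+)-u_0(x-)<\frac2{\gamma-1}\big(a_0(x-)+a_0(x+)\big)\quad\text{for all }x .$$
The condition is automatic if $u_0$ is continuous.

### 3.3 Main theorems

**Theorem 3.2 (Global existence).** *Let $1<\gamma<3$ and let $U_0$ satisfy (3.2). An entropy solution on $[0,\infty)\times\mathbb R$ exists if and only if $U_0$ is admissible.*

**Theorem 3.3 (Data with a shock).** *If $U_0$ is admissible and has a dissipative jump, there are infinitely many global entropy solutions. They include a sequence, uniformly bounded on each strip, which converges weakly-$*$ and has no almost everywhere convergent subsequence.*

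In particular, strong convergence of a consistent approximation can fail in one dimension even for exact solutions with fixed data.

**Theorem 3.4 (Relaxation).** *Every subsolution $z$ is the weak-$*$ limit of uniformly bounded solutions $z_n$ of (3.1) with the same initial values, such that $z_n=z$ outside $\Omega$ and $z_n\in K_\kappa$ almost everywhere.*

The set $\mathcal H_\kappa$ is optimal. Indeed, $u^2+pv=-\det D^2\phi$ is weakly continuous, hence so is $I$. Jensen's inequality then places every bounded weak limit of solutions with the given $\kappa$ in $\overline{\mathcal H_\kappa}$.

## 4. Essential results

The plane waves of (3.1) include the directions
$$\Lambda=\{(a,-\sigma a,-\sigma^2a,b,\sigma b):a,b,\sigma\in\mathbb R\}\cup\mathbb R(0,0,0,0,1).$$
A $\Lambda$-segment is a segment parallel to one of these. The lamination hull $\mathcal U^{lc}$ is obtained from $\mathcal U$ by repeatedly adjoining $\Lambda$-segments with endpoints in the set. It is open if $\mathcal U$ is open.

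The function $I$ is affine on $\Lambda$-segments, so $\mathcal H_\kappa^{lc}=\mathcal H_\kappa$. Given a state and any $\sigma,b\in\mathbb R$, there is a $\Lambda$-line through it on which $(v,p,I,q)$ equals
$$\Big(v+a,\ \ p-\sigma^2a,\ \ I+ba,\ \ q+\sigma\Big[\frac{3p-\sigma^2v}2+\beta b\Big]a-\sigma^3a^2\Big).\tag{4.1}$$

The linear map $T_\kappa z=(v,\kappa^{1/2}u,\kappa p,\kappa E,\kappa^{3/2}Q)$ preserves $\Lambda$ and carries $K=K_1$ and $\mathcal H=\mathcal H_1$ to $K_\kappa$ and $\mathcal H_\kappa$. The following maps, written in the variables $(v,u,p,I,q)$, are affine in $z$ and preserve $K$, $\mathcal H$ and $\Lambda$-segments:

- translation of $u$;
- the reflection $(u,q)\mapsto(-u,-q)$;
- the scaling to $(\lambda v,\lambda^{(1-\gamma)/2}u,\lambda^{-\gamma}p,\lambda^{1-\gamma}I,\lambda^{(1-3\gamma)/2}q)$.

### 4.1 States close to the constitutive set

Set
$$\xi=\log v+\frac{\log I}{\gamma-1},\qquad \eta=\log p-\frac{\gamma\log I}{\gamma-1},\qquad \zeta=\frac q{2p\sqrt{\gamma pv}} .$$
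Then $K=\{\xi=\eta=\zeta=0\}$ and $\mathcal H=\{\xi,\eta>0\}$. For small $\xi_*$ let
$$\mathcal U=\{0<\xi<\xi_*,\ \ |\xi-\eta|<\xi^{7/4},\ \ |\zeta|<\xi/2\}.$$
This open subset of $\mathcal H$ is invariant under the three symmetries, and $K\subset\overline{\mathcal U}$.

**Lemma 4.1.** *If $\xi_*$ is small, each $z_0\in\mathcal U$ lies on a $\Lambda$-segment whose endpoints belong to $\mathcal U$ and satisfy*
$$\xi\le\tfrac45\xi_0,\qquad|\log(v/v_0)|\le C\sqrt{\xi_0},\qquad|u-u_0|\le C\sqrt{p_0v_0\xi_0}.$$

*Proof.* By reflection assume $\zeta_0\ge0$. Put
$$\alpha^2=\frac{\xi_0}{2\gamma},\qquad\mu=\frac{\gamma(\gamma+1)}3,\qquad\gamma'=\gamma-\mu\alpha^2.$$
Take the $\Lambda$-line with $\sigma=\sqrt{\gamma'p_0/v_0}$ on which
$$v=v_0(1+a),\qquad p=p_0(1-\gamma'a),\qquad I=I_0(1-(\gamma-1)a).$$
Since $I_0=p_0v_0e^{-\xi_0-\eta_0}$, the bracket in (4.1) is $O(p_0\alpha^2)$. For $|a|\le2\alpha$, Taylor expansion gives
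$$\xi=\xi_0-\tfrac\gamma2a^2+O(\alpha^3),\qquad\zeta=\zeta_0-\tfrac\gamma2a^2+O(\alpha^3),$$
$$\xi-\eta=\xi_0-\eta_0+\mu a(a^2-\alpha^2)+O(\alpha^4).$$
Choose $a=\pm\alpha-(\xi_0-\eta_0)/(2\mu\alpha^2)=\pm\alpha+O(\alpha^{3/2})$. At both points,
$$\xi-\eta=O(\xi_0^2),\qquad\xi=(\tfrac34+o(1))\xi_0,\qquad|\zeta|\le(\tfrac14+o(1))\xi_0.\qquad\square$$

### 4.2 The lamination hull

**Proposition 4.2.** $\mathcal U^{lc}=\mathcal H$.

*Proof.* Let $\mathcal V=\mathcal U^{lc}\subset\mathcal H$. By the symmetries, membership in $\mathcal V$ depends only on $(v,p,I,q)$. For fixed $(v,p)$, the section of $\mathcal V$ in the $(I,q)$-plane is open, convex and symmetric in $q$.

*Step 1: $pv^\gamma$ is unbounded on $\mathcal V$.* Consider a state with $v=1$, $q=0$, $p>1$ and $1\le I\le p^{1-1/\gamma}$. For $V>1$ take the line (4.1), with $\sigma>0$, along which $(v,p,I)$ reaches $(V,V^{-\gamma},V^{1-\gamma})$. At that point $q=\sigma H(V)$, where
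$$H(V)=\tfrac p2(V-2)+V^{-\gamma}(V-\tfrac12)+\beta(V^{1-\gamma}-I).$$
Let $V_*=1+a$ solve $V_*^{-\gamma}=p(1-\gamma a)$ with $a>0$. Then $\sigma^2<\gamma p$ precisely when $V>V_*$. Since $V_*^{1-\gamma}-I\le-(\gamma-1)aV_*^{-\gamma}$,
$$H(V_*)\le p\Big[\tfrac{3-\gamma}2a-\gamma a^2-\tfrac{3-\gamma}2a(1-\gamma a)\Big]=-\tfrac{\gamma(\gamma-1)}2pa^2<0 .$$
So $H$ has a root $V>V_*$. The corresponding segment ends in $K$, and $pv^\gamma$ initially increases strictly along it.

If the starting state lies in $\mathcal V$, arbitrarily small translates of the segment lie in $\mathcal V$, because $\mathcal V$ is open and $K\subset\overline{\mathcal V}$.

Suppose $M=\sup_{\mathcal V}pv^\gamma<\infty$. Take states of $\mathcal V$ with $v=1$, $q=0$, $p_n\to M$ and $I_n$ convergent. Their roots $V_n$ are bounded. Any limit of $V_n$ is a root of the limiting $H$ and is at least $V_*$, hence larger than $V_*$. The limiting segment lies in $\overline{\mathcal V}$ and contains points with $pv^\gamma>M$, a contradiction.

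*Step 2: $q$ is unrestricted.* Now take $p_n\to\infty$. Then $I_n/p_n\to0$, so $V_n\to2$ and $\sigma_n^2/p_n\to1$. At $v=V_n-a$ the segment has $q=\sigma_n^3a(V_n-1-a)$. For $a=\pi/\sigma_n^2$ we get, locally uniformly in $\pi>0$,
$$(v,p,I)\to(2,\ 2^{-\gamma}+\pi,\ 2^{1-\gamma}),\qquad q\to\infty .$$
Fix $(v,p)$ with $pv^\gamma>1$. Translate the segments slightly into $\mathcal V$, select by continuity a point with exactly this value of $pv^\gamma$, and rescale. We find that the section at $(v,p)$ contains points $(I_n',\pm q_n)$ with $I'_n\to v^{1-\gamma}$ and $q_n\to\infty$. Being open and convex, it equals $(v^{1-\gamma},I^*(v,p))\times\mathbb R$ for some $I^*>v^{1-\gamma}$.

*Step 3.* The lines with $\sigma=0$ show that $I^*(\cdot,p)$ is concave on $(p^{-1/\gamma},\infty)$. It is positive, hence nondecreasing. Letting $v\downarrow p^{-1/\gamma}$ gives $I^*\ge p^{1-1/\gamma}$. $\square$

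### 4.3 Proof of Theorem 3.4

Cover $\Omega$, up to a null set, by disjoint small discs on which $E$ has small oscillation. On each disc replace the Lipschitz potential $\psi$ by $\psi+\sum\chi_i(\psi*\eta_i-\psi)$. Here $\chi_i$ is a locally finite partition of unity and the $\eta_i$ are sufficiently fine mollifiers. This keeps the boundary values of $\psi$, changes $E$ uniformly little, and keeps $Q$ bounded. The change tends weakly to zero with the radii. We may therefore assume that $Q$ too is continuous almost everywhere in $\Omega$.

For suitable constants $C_N$ increasing with $N$, the bounded open sets
$$\mathcal U_N=\{z\in\mathcal U:\ |\log v|+C_1\sqrt\xi<N,\ \ |u|+C_N\sqrt\xi<N+C_N\}$$
exhaust $\mathcal U$, and the splitting of Lemma 4.1 has its endpoints in $\mathcal U_N$ whenever $z_0\in\mathcal U_N$. By Proposition 4.2 and compactness, $T_\kappa^{-1}z$ ranges on $\Omega$ in $\mathcal O=\mathcal U_N^{lc}$ for some $N$. The set $\mathcal O$ is bounded, and $v,p$ are bounded below on it.

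For $z_0\in\mathcal O$, let $f(z_0)$ be the infimum of the mean value of $\operatorname{dist}(z_0+w,K)$ over a disc. The infimum is taken over $w=\mathcal L(\phi,\psi)$ with smooth compactly supported potentials and $z_0+w\in\mathcal O$. By scaling and covering, the disc can be replaced by any bounded open set.

Cutting off the potentials of a high-frequency plane wave gives a field which stays near a prescribed $\Lambda$-segment. It equals the endpoints on open sets of nearly the prescribed proportions. Hence $f$ is convex on $\Lambda$-segments in $\mathcal O$. Also $f\le\operatorname{dist}(\cdot,K)$. Iterating Lemma 4.1 gives $f=0$ on $\mathcal U_N$, and therefore on $\mathcal O$.

We finish with the Baire argument of [11]. Let $X_0$ consist of the fields $w=\mathcal L(\phi,\psi)$, with $\phi,\psi\in C_c^\infty(\Omega)$, such that $z+w\in T_\kappa\mathcal O$ almost everywhere. Let $X$ be its weak closure in $L^2$. Insert the perturbations just found in small disjoint discs around continuity points. This shows that every $w\in X$ is a weak limit of $w_n\in X_0$ with $\int_\Omega\operatorname{dist}(z+w_n,K_\kappa)\to0$.

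The identity from the compact metric space $X$ to strong $L^2$ is of Baire class one, so its continuity points are dense. At each of them $z+w\in K_\kappa$ almost everywhere. Since $0\in X$, the theorem follows. $\square$

### 4.4 Local solutions

The next result is a variant of the large-data theory of Schochet [24]. We give the interaction functional because we also need property (c).

**Proposition 4.3.** *Let $\mathcal K\subset\{v,p>0\}$ be compact. There are $\delta_0,L_0,C>0$ with the following property. Let $U_0$ be admissible, with its range and the Riemann solutions at its jumps contained in $\mathcal K$. Let $\delta\le\delta_0$ and $\ell>0$, and let $Z$ be a finite set containing no dissipative jump. Suppose every interval $J$ of length $4\ell$ contains at most one point of $Z$ and satisfies $\operatorname{Var}(U_0;J\setminus Z)\le\delta$.*

*Then there is an entropy solution of class $\mathcal B$ on $[0,\ell/L_0]\times\mathbb R$, with values in a fixed compact neighbourhood of $\mathcal K$ and speeds below $L_0$, such that:*

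*(a) For some $R_0$ it extends for all times to $\{|y|\ge R_0+L_0t\}$. There it is of class $\mathcal B$ and tends to $U_0(\pm\infty)$ as $y\to\pm\infty$, uniformly for bounded $t$.*

*(b) It is constant in the domain of determinacy of any interval where $U_0$ is constant. It is continuous at $(0,y)$ whenever $U_0$ is continuous at $y$.*

*(c) If $u_0,p_0$ are continuous at $Z$, then $(u,p)$ has variation at most $C\delta$ on vertical lines. If moreover $\kappa_t=0$, then along any curve $t=T(y)$ with $\pm1/T'$ between the bounds of $c$,*
$$|\partial_tw_\mp|\big(\{T(y)<t<T(y)+h\}\big)\le C\delta h.\tag{4.2}$$

*Proof.* We use the front tracking algorithm of [2, Chapter 7], with contacts exactly stationary. Strengths are measured in the coordinates $(w_+,w_-,k)$. Rarefaction curves are coordinate lines, and shock curves differ from them at third order.

Call acoustic and non-physical fronts *moving*, and call a contact at a point of $Z$ *central*. At a central contact we use the accurate solver for acoustic fronts and the simplified solver for non-physical ones.

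It suffices to estimate on trapezoids with sides of speed $L_0$, based on the intervals $J$ or on two half-lines of small variation. Initially the total strength, apart from the central contact and the two rarefaction fans leaving it, is $O(\delta)$. Assume inductively that this persists, with every non-central front of strength $O(\delta)$. The error of an interaction, meaning the new strengths plus the changes of the old ones after cancellation, is bounded as follows.

1. A moving front $\alpha$ meets a small contact $\alpha'$. The error is $O(\alpha\alpha')$, and that of the contact is $O(\delta\alpha\alpha')$.
2. Two moving fronts meet. The error is $O(\delta\alpha\alpha')$, by the third-order tangency.
3. A moving front $\alpha$ meets the central contact. The outgoing strength is $O(\alpha)$, since the acoustic wave curves are transversal in the $(u,p)$-plane.

Let $Q_m$ be Glimm's potential for approaching pairs of moving fronts, and $Q_c$ that for moving fronts and small contacts. Let $V_{in}$ be the strength approaching the central contact. The fans approach neither each other nor the centre, so
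$$\mathcal G=Q_m+NV_{in}+N^2Q_c$$
is initially $O(N^2\delta)$. In the three cases its change is at most
$$(C+CN-N^2/2)\alpha\alpha',\qquad(-1+O(N^2\delta))\alpha\alpha',\qquad(C-N+O(N^2\delta))\alpha .$$
Fix $N$ large and then $\delta_0$ small. Then $\mathcal G$ decreases and the sum of all errors is $O(\delta)$. This closes the induction and keeps the states near $\mathcal K$.

Physical fronts approaching the centre are created only by the accurate solver away from it, so there are finitely many fronts. Let fronts keep their generation at the centre. Write $m_j$ and $c_j$ for the strengths of moving fronts and of small contacts of generation at least $j$. The same interaction bounds give $m_{j+1}\le C\delta m_j+Cc_j$ and $c_{j+1}\le C\delta(m_j+c_j)$. These quantities decay geometrically, so the non-physical strength can be made to vanish. Convergence to an entropy solution now follows as in [2, Sections 7.3 and 7.4].

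Properties (a) and (b) follow by localizing the estimates. At any time $t$, localize also at a point which is not an atom of a weak limit of the variation measures of the approximations. Then $U$ has arbitrarily small oscillation just above that point. By the Lebesgue density theorem, $U$ is continuous almost everywhere.

In case (c) there are no large fans. The strength of a family crossing a curve transversally is at most its initial strength plus the errors, hence $O(\delta)$. This gives the bound on vertical lines. Integrated over translates of the curve, it also bounds by $C\delta h$ the contribution to (4.2) of all fronts outside the $\pm$ family.

Across a $\pm$ front, $w_\mp$ jumps only if the front is a shock. That jump is of the order of the jump of $\kappa$. If $\kappa_t=0$ in the limit, this contribution tends to zero locally, and (4.2) follows by lower semicontinuity. $\square$

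## 5. Global solutions for data with a dissipative jump

To *add the potential* $\phi$ means to add $(\phi_{yy},\phi_{ty},-\phi_{tt})$ to $U$. The *wedge of speed $L$* is the $C^{1,1}$ function
$$\Psi_L=t^2(1-\xi^2)^2,\qquad\xi=y/(Lt),$$
on $\{|y|<Lt\}$, extended by zero. On that set,
$$\partial_{tt}\Psi_L=2+6\xi^4,\qquad|\partial_{ty}\Psi_L|\le8/L,\qquad|\partial_{yy}\Psi_L|\le8/L^2.\tag{5.1}$$

### 5.1 A subsolution for a short time

**Lemma 5.1.** *Under the hypotheses of Theorem 3.3 there is a subsolution on a short time interval for which $\Omega$ is a nonempty finite union of wedges. For large $|y|$ it equals a solution $U^{out}$ with property (a) of Proposition 4.3.*

*Proof.* Choose dissipative jumps $y_1<\dots<y_N$, with $N\ge1$, including all those of size at least $\delta_0/2$. On each complementary interval, extend $U_0$ by its one-sided limits and apply Proposition 4.3. This gives solutions $z^0,\dots,z^N$. Near $y_j$, with $z_R$ the Riemann solution at $y_j$, put
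$$z=z^{j-1}+z^j+z_R-z_0(y_j-)-z_0(y_j+).$$
For a short time this defines a solution of (3.1). It is an entropy solution outside the cones $|y-y_j|\le L_0t$, and $z-z_R\to0$ uniformly as $(t,y)\to(0,y_j)$.

We treat each jump separately and take $y_j=0$. Let $\kappa^\circ=\kappa_0(0\pm)$ for $\pm y>0$. In the Riemann solution $pv^\gamma\ge\kappa^\circ$, strictly behind the shock. Evaluating at $t=1$, we therefore have
$$b=\int\big(E_R-E_-(U_R,\kappa^\circ)\big)dy\ \ge\ b'=\int(E_+-E_-)(U_R,\kappa^\circ)\,dy>0 .$$
Add the potential $-(d/L)\Psi_L$ to $U_R$, where $\frac85\big(v_0(0-)+v_0(0+)\big)d=b-b'/2$. For large $L$, (5.1) gives $p\ge\kappa^\circ v^{-\gamma}+d/L$ in the wedge. Since $\partial_pE_-=v/2$, as $L\to\infty$ we get
$$\int(E_--E_R)\,dy\to-b'/2,\qquad\liminf\int(E_+-E_R)\,dy\ge b'/2.$$

Fix $L>L_0$ large and add the same potential to $z$. Set $\kappa=\kappa^\circ+\varepsilon$ in the wedge and $\kappa=pv^\gamma$ outside it. Take $\varepsilon$ small and then the time small. Then $\kappa$ is nondecreasing, $p-\kappa v^{-\gamma}$ has a positive lower bound in the wedge, and
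$$\pm\int_{-Lt}^{Lt}(E_\pm-E)\,dy\ge b't/4 .$$
In the wedge put $E'=E_-+\lambda(t)(E_+-E_-)$, with $\lambda$ determined by $\int(E'-E)\,dy=0$. Then $\lambda$ stays in a compact subset of $(0,1)$ and $|\lambda'|\le C/t$. Hence $E'$ is of class $\mathcal B$. The flux
$$Q'=Q-\partial_t\int_{-\infty}^y(E'-E)\,dy\tag{5.2}$$
is bounded and equals $Q$ outside the wedge. Since $\mathcal H_\kappa$ imposes no condition on $Q'$, we have a subsolution. $\square$

### 5.2 A dissipative solution on the line

In Eulerian variables put $m=\varrho u$ and $\Pi=\varrho u^2+p$, and let $Y(t,x)$ be the mass coordinate. The first two equations of (3.1) say that
$$Y=\Phi_x,\qquad(\varrho,m,\Pi)=(\Phi_{xx},-\Phi_{tx},\Phi_{tt})$$
for a potential $\Phi$. Moreover $\varrho E_-=\Pi/2+\beta\kappa\varrho^\gamma$ is convex in these variables.

Let $\chi_R$ be a cut-off equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, with derivatives bounded independently of $R$.

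**Lemma 5.2.** *Let $\tilde\kappa(y)$, $\varrho_0=Y_0'$ and $m_0$ have bounded variation. Assume that $\tilde\kappa$ is continuous and that $\tilde\kappa,\varrho_0$ have positive lower bounds. On any $[0,T']$ there are a continuous $Y\in W^{1,1}_{loc}$, with $\varrho=Y_x\ge0$ and $m=-Y_t$, and measures $\Pi,P\in L^\infty(0,T';\mathcal M_{loc})$ such that*
$$m_t+\Pi_x=0,\qquad\Pi-P\ge m^2/\varrho,\qquad P\ge\tilde\kappa(Y)\varrho^\gamma,\tag{5.3}$$
*with initial values $Y_0,m_0$. Spatial translates of $(\varrho,m,\Pi)$ converge to the far-field constants, locally in total variation. The energy $\mathcal E=\Pi/2+\beta P$ satisfies*
$$\int\chi_R(\mathcal E(t)-\mathcal E_0)\,dx\le-t(\mathcal Q_+-\mathcal Q_-)+o(1)\qquad(R\to\infty),\tag{5.4}$$
*uniformly for almost all $t$. Here $\mathcal E_0=\frac{m_0^2}{2\varrho_0}+\frac{\tilde\kappa(Y_0)\varrho_0^\gamma}{\gamma-1}$, and $\mathcal Q_\pm$ are the far-field energy fluxes.*

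*Proof.* Let $\bar u(x)$ and $\bar p(y)$ be mollifications at unit scale of $u_0$ and $\tilde\kappa v_0^{-\gamma}$. Put $e=\tilde\kappa(y)v^{1-\gamma}/(\gamma-1)$ and $\bar h(y)=\min_v(e+\bar pv)$.

We use von Neumann's particle chain. For $|j|\le h^{-2}$ solve
$$\dot X_j=u_j,\qquad h\dot u_j=p_{j-1}-p_j,\qquad p_j=\tilde\kappa(jh)v_j^{-\gamma},\qquad v_j=(X_{j+1}-X_j)/h,$$
with $X_j(0)=Y_0^{-1}(jh)$ and $u_j(0)=u_0(X_j(0))$. The two exterior pressures are given by $\bar p_j=\bar p(jh)$. With $\bar u_j=\bar u(X_j)$, set
$$\mathcal R=h\sum\tfrac12(u_j-\bar u_j)^2+h\sum\big(e(jh,v_j)+\bar p_jv_j-\bar h(jh)\big).$$
Summation by parts gives
$$\dot{\mathcal R}=-\sum(p_j-\bar p_j)(\bar u_{j+1}-\bar u_j)-\sum(\bar p_j-\bar p_{j-1})(u_j-\bar u_j)-h\sum\bar u'(X_j)u_j(u_j-\bar u_j).\tag{5.5}$$

The cells with $v_j$ below a small constant have total mass at most $C\mathcal R$. So the mass and energy in any unit interval are at most $C(1+\mathcal R)$. The suprema of $|\bar u'|$ and $|\bar p'|$ over unit intervals are summable, and therefore $\dot{\mathcal R}\le C(1+\mathcal R)$. Since the data are $BV$, $\mathcal R(0)$ has a finite limit as $h\to0$. Thus the chain exists on $[0,T']$, $\mathcal R$ is uniformly bounded, and the sums in (5.5) have uniformly small tails.

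Put $Y^h=jh$ and $P^h=p_j$ on $(X_j,X_{j+1})$, and
$$(\varrho^h,m^h,\Pi^h-P^h)=h\sum(1,u_j,u_j^2)\,\delta_{X_j}.$$
These measures satisfy the linear equations exactly, on intervals which exhaust $\mathbb R$.

The piecewise linear interpolant of $Y^h$ differs from $Y^h$ by at most $h$ and is bounded in $L^\infty W^{1,\gamma}_{loc}$. Also $Y^h_t$ is bounded in $L^\infty\mathcal M_{loc}$. Hence $Y^h\to Y$ locally uniformly along a subsequence, and (5.3) follows by convexity. The limit of (5.5) is
$$\int\mathfrak r(t)\le\int\mathfrak r_0+\int_0^t\!\!\int\mathfrak s,\tag{5.6}$$
where $\mathfrak r=\mathcal E+\mathfrak l\ge0$ and
$$\mathfrak l=-\bar um+\tfrac12\bar u^2\varrho+\bar p(Y)-\bar h(Y)\varrho,\qquad\mathfrak s=-\bar u'(\Pi-\bar um-\bar p(Y))-\bar p'(Y)(m-\bar u\varrho).$$

Both $\mathfrak r$ and $\mathfrak s$ are finite measures on the strip. In particular $Y\to\pm\infty$ as $x\to\pm\infty$, and strict convexity gives the convergence of the translates.

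The linear equations imply
$$\mathfrak l_t+\big(-\bar u\Pi+\tfrac12\bar u^2m-\bar h(Y)m+\bar u\bar p(Y)\big)_x=\mathfrak s .$$
The flux here has the far-field values $-\mathcal Q_\pm$. Testing with $\chi_R$ and subtracting from (5.6) gives (5.4). $\square$

### 5.3 Continuation of a subsolution

**Proposition 5.3.** *Let a subsolution on $[0,t_5]$ equal $U^{out}$ for large $|y|$, and let $[t_1,t_5)\times(-a,a)\subset\Omega$. For every $T>t_5$ there is a subsolution on $[0,T]$ which agrees with it for $t\le t_1$, equals $U^{out}$ for large $|y|$, and has $[t_1,T)\times(-a,a)\subset\Omega$.*

*Proof.* Fix $t_1<t_2<t_3<t_4<t_5$ and $T'=T+1$. By hypothesis, $\int(E-E_-)\,dy\ge b_0>0$ on $[t_1,t_5]$. Until Step 4 we freeze the entropy for $t\ge t_2$ at $\kappa_2=\kappa(t_2,\cdot)$. This only lowers $E_-$.

*Step 1: an auxiliary extension.* Let $\phi,\psi$ be the potentials of $z$, continued by those of $U^{out}$. Take a smooth $\sigma(t)\in[0,t_5)$ with $\sigma(t)=t$ for $t\le t_4$. Replace $\phi$ by
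$$\chi_1(y/S)\,\phi(\sigma(t),y)+(1-\chi_1(y/S))\,\phi(t,y),$$
and do the same with $\psi$. The new $v$ is a convex combination of old values plus $O(1/S)$. For large $S$ we obtain a bounded solution of (3.1) on $[0,T']$ with $\inf v>0$. It is unchanged for $t\le t_4$ and for large $|y|$. Call its energy and flux $E^\flat,Q^\flat$.

Next we make room for a continuous majorant of the entropy. Put $\kappa^r(y)=\sup_{|y'-y|\le r}\kappa_2(y')$. Choose a continuous $\tilde\kappa\in BV$ with $\kappa^{2r}\le\tilde\kappa\le\kappa^{4r}$. Let
$$G=C_1(\tilde\kappa-\kappa_2),\qquad g=G*\tfrac12e^{-|y|}.$$
Then $g''=g-G$, $|g'|\le g$, and $\|G\|_1+\|g\|_1+\|g\|_\infty=O(r)$.

Take $\Theta(t)=C_2\sinh^3\big(C_1(t-t_2)_+\big)$ with $\Theta(t_3)=1$, so that $\Theta''\ge C_1^2\Theta$. Adding the potential $-\Theta g$ changes $v$ by $\Theta(G-g)$ and $p$ by $\Theta''g$. Call the result $U^\flat$.

Fix $C_1$ large and then $r$ small. The inequality $p\ge\kappa_2v^{-\gamma}$ is preserved wherever it held. For $t\ge t_3$ it improves there to $p\ge\tilde\kappa v^{-\gamma}$. The change of $U$ is $O(r)$ in $L^1$. So the energy gap remains at least $b_0/2$ up to time $t_4$, also when computed with $\tilde\kappa$.

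*Step 2: gluing.* Pass to the Eulerian variables of $U^\flat$, with potential $\Phi^\flat$. Put
$$P^\flat=\tilde\kappa(Y^\flat)(\varrho^\flat)^\gamma,\qquad\mathcal E^\flat=\Pi^\flat/2+\beta P^\flat,\qquad\mathcal A=\varrho^\flat E^\flat.$$
The available energy $\mathcal A$ obeys a conservation law with far-field fluxes $\mathcal Q_\pm$, and $\mathcal E^\flat-\mathcal A\in C([t_3,T'];L^1)$.

Let $\Phi^{in}=\Phi^\flat$ up to time $t_4$, and continue it by Lemma 5.2. By (5.4),
$$\int\chi_R(\mathcal E^{in}-\mathcal A)\,dx\le-b_0/2+o(1)\qquad\text{on }[t_3,T'].\tag{5.7}$$

The function $\Delta=\Phi^{in}-\Phi^\flat$ is uniformly semiconvex by (5.3), and it vanishes for $t\le t_4$. The translates of $\Delta_{tt}$ tend to zero, hence so do those of $\Delta$ in $L^1_{loc}$. By semiconvexity, $\Delta$ and $\nabla\Delta$ are bounded and tend to zero as $|x|\to\infty$, uniformly for $t\le T+\frac12$. Fix $R_1$ such that for $|x|\ge R_1$ we have $|\Delta_x|\le r/2$, and $U^\flat$ satisfies the inequalities in (5.3).

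Define
$$\Phi=\Phi^\flat+(1-\lambda)\chi_R\Delta+\Psi,\qquad\mu=1-(1-\lambda)\chi_R\ge\lambda,$$
$$P=(1-\mu)P^{in}+\mu P^\flat+\tfrac12\Psi_{tt}.$$
The terms of $D^2\Phi$ containing derivatives of $\chi_R$ are bounded by some $\delta_R\to0$. They are supported in the two windows $R\le|x|\le R+1$, $t\ge t_4$.

The function $\Psi$ is a sum of four wedges with vertices at time $t_3$:

- one of amplitude $A\lambda$ and speed $L$, covering $|x|\le R_1$ for $t\ge t_4$;
- two of amplitude $\sqrt{\delta_R}$ and speed $L$, covering the windows;
- one of speed at least $L$ and arbitrarily small amplitude, covering a neighbourhood of $\mathcal C=[t_4,T+\frac12]\times[-R-1,R+1]$.

We choose $A$ large, then $L$ large, then $\lambda$ small, then $R$ large, and finally the last wedge.

We have $(\varrho,m,\Pi,P)=(1-\mu)(\varrho,m,\Pi,P)^{in}+\mu(\varrho',m',\Pi',P')$, where
$$\Pi'=\Pi^\flat+\frac{\Psi_{tt}}\mu,\qquad P'=P^\flat+\frac{\Psi_{tt}}{2\mu},\qquad|\varrho'-\varrho^\flat|+|m'-m^\flat|\le\frac CL\frac{\Psi_{tt}}\mu\le\frac{CA}L.$$
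Moreover $|Y-Y^{in}|\le r$ everywhere. Also $|Y-Y^\flat|\le r$, except in $\{|x|\le R_1,\ t\ge t_4\}$, where instead $\Psi_{tt}/\mu\ge2A$. By convexity, $\varrho$ has a positive lower bound and
$$\Pi-P\ge\frac{m^2}\varrho+\frac{\Psi_{tt}}4,\qquad P\ge\kappa^r(Y)\varrho^\gamma+\frac{\Psi_{tt}}4.\tag{5.8}$$
The energy $\mathcal E=\Pi/2+\beta P$ satisfies
$$\mathcal E-\mathcal A=(1-\lambda)\chi_R(\mathcal E^{in}-\mathcal A)+\mu(\mathcal E^\flat-\mathcal A)+\tfrac{1+\beta}2\Psi_{tt}.$$
By (5.7) and the choice of parameters, its integral is at most $-b_0/4$.

*Step 3: regularization.* Outside $\mathcal C$, $D^2\Phi$ is of class $\mathcal B$. Take a cut-off $\chi$ equal to $1$ near $\mathcal C$ and supported in the last wedge. Set $\hat\Phi=\Phi+\chi(\Phi*\eta_\varepsilon-\Phi)$.

The terms containing derivatives of $\chi$ are $O(\varepsilon)$ and are absorbed by the margins in (5.8). For small $\varepsilon$, the values of $Y$ within the mollification radius differ from $\hat Y$ by less than $r$. Jensen's inequality therefore gives $\hat\Pi-\hat m^2/\hat\varrho\ge\kappa_2(\hat Y)\hat\varrho^\gamma$. The energy gap is at least its own time average minus $o(1)$.

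Return to the mass coordinate $\hat Y$. We obtain $\hat U$ of class $\mathcal B$ on $[0,T]$, with $\inf\hat v>0$, solving the first two equations of (3.1). It equals $U^\flat$ for $t\le t_3$ and for large $|y|$. For $t\ge t_2$ it satisfies $\hat p\ge\kappa_2\hat v^{-\gamma}$. On $[t_1,T]$ the continuous functions
$$b_\pm(t)=\int\big(E^\flat-E_\pm(\hat U,\kappa)\big)\,dy$$
satisfy $b_->0$ and $b_+\le b_-$. On $[t_1,t_2]$ we also have $b_+<0$.

*Step 4: restoring energy conservation.* Let $v_\pm$ be the far-field values of $v$. Choose a smooth $\pi$ on $[t_1,T]$, positive for $t>t_1$ and equal to $\varepsilon_0(t-t_1)$ on $[t_1,t_2]$ with $\varepsilon_0$ small, such that
$$\tfrac\gamma3b_+(t)<M(t):=\tfrac12(v_-+v_+)\pi(t)\sqrt{t-t_1}<b_-(t).\tag{5.9}$$
This is possible because $\gamma<3$.

Let $W$ be large, $W'=\frac14W\sqrt{t_2-t_1}$, and $\tau(y)=t_1+y^2/W^2$. Replace the potential $-\Theta g$ by $-\Theta g\,\chi_1(y/W')$. For $|y|>2W'$ use again the entropy of $U^{out}$. Since $g\to0$ at infinity, this violates $p\ge\kappa v^{-\gamma}$ by at most $o(1/W)$. It changes $b_\pm$ by $o(1)$.

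On $\{t>\tau(y)\}$ add the potential
$$-\frac1W\int_{\tau(y)}^t(t-s)\pi(s)\,ds .$$
It changes $p$ by $\pi(t)/W$, $u$ by $O(\pi(t)/W^2)$ and $v$ by $O(\pi(t)/W^3)$. These changes are of class $\mathcal B$, because $\pi(t_1)=0$. For large $W$, the function $p-\kappa v^{-\gamma}$ has a positive lower bound on $\Omega'=\Omega\cup\{t>\tau\}$.

Let $E'_\pm$ denote the new energy bounds. In the far field $\partial_pE_-=v/2$ and $\partial_pE_+=3v/(2\gamma)$. Hence, uniformly in $t$ as $W\to\infty$,
$$\int(E'_--E^\flat)\,dy\to M-b_-<0,\qquad\int(E'_+-E^\flat)\,dy\to\tfrac3\gamma M-b_+>0.$$
So there is a Lipschitz $\lambda(t)\in(0,1)$ for which $E^{(2)}=E'_-+\lambda(E'_+-E'_-)$ satisfies $\int(E^{(2)}-E^\flat)\,dy=0$.

On $[t_1,t_2]$ put also
$$E^{(1)}=E+\tfrac12(E'_+-E_++E'_--E_-)+d(t)\mathbf 1_{(-a,a)},$$
with $d$ fixed by the same integral condition. Then $d=O(\varepsilon_0)$, so $E^{(1)}$ lies uniformly between $E'_\pm$ on $\Omega'$.

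Define $E'$ by passing from $E^{(1)}$ to $E^{(2)}$ with a time cut-off on $[(t_1+t_2)/2,t_2]$. There $\{t>\tau\}$ already covers $\Omega$. The difference $E'-E^\flat$ has zero integral and is supported in $\{t\ge\tau\}$, whose time sections are intervals. Formula (5.2), with $E^\flat,Q^\flat$, gives a bounded flux that is unchanged outside $\Omega'$. $\square$

### 5.4 Proof of Theorem 3.3

Start from Lemma 5.1 and apply Proposition 5.3 repeatedly, with $t_1\to\infty$. This gives $z$ and $\kappa$ on $[0,\infty)\times\mathbb R$ which form a subsolution on every finite interval.

Apply the construction of Theorem 3.4 in each set $\Omega\cap\{j<t<j+1\}$. The resulting solutions $z_n$ have $pv^\gamma=\kappa$, so they are entropy solutions. Their weak limit $z$ lies outside $K_\kappa$ on $\Omega$. Hence no subsequence converges almost everywhere. $\square$

## 6. The flow before the first shock

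At a vertical line $y=y_0$, we call $w_+$ on its left and $w_-$ on its right *incoming*, and the other two invariants *outgoing*. The traces of $u$ and $p$ from the two sides agree. Therefore, on the line,
$$\text{sum of incoming}=\big(k(y_0-)+k(y_0+)\big)p^\theta=\text{sum of outgoing}.\tag{6.1}$$

### 6.1 Lipschitz regularity

**Lemma 6.1.** *In Proposition 4.3 let $u_0,p_0$ be continuous, and suppose the solution has no shocks. If $\delta$ is small in terms of $\mathcal K$, then $(u,p)$ is Lipschitz on $[t',t'']\times\mathbb R$ whenever $0<t'<t''<t_0:=\ell/L_0$.*

*Proof.* We have $\kappa=\kappa(y)$. Call $y\notin Z$ *good* if $(u,p)(\cdot,y)$ is continuous. Write $\Delta f=f(t_2,y)-f(t_1,y)$, and call $t_2-t_1$ the lag of this increment.

Fix $h>0$. Let $M$ be the supremum of
$$d\,(|\Delta u|+|\Delta p|)/h,\qquad d=\min(t_1,t_0-t_2),$$
over good $y$ and lags in $[0,h]$. It suffices to bound $M$ independently of $h$, since the equations then also bound $u_y$ and $p_y$.

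Suppose $M$ is large. Choose a nearly maximal increment and put $A=Mh/d$. Then $A\le C\delta$. At times within $d/2$ of this increment, all increments with lag at most $10h$ are $O(A)$. The constructions below move in time by only $O(d/M)$.

*Step 1.* We adapt an argument of Dafermos [10]. Let $T'=1/c(T,y)$ be a Carathéodory solution. Let $\bar u,\bar p$ be the time averages between $T(y)$ and $T(y)+s$, and $\Delta_s$ the corresponding increment. By (2.1),
$$s\bar u'=\Delta_sv+\Delta_su/c,\qquad s\bar p'=-\Delta_su+\Delta_sp/c .$$
The quantity $B=\Delta_sv+\Delta_sp/c^2$ is nonnegative and comparable to $|\Delta_sp|^2$. We have $s(\bar u'+\bar p'/c)=B$ and $s\bar p'=\Delta_sw_-+O(B)$. Hence
$$d(\bar u+k\bar p^\theta)-\bar p^\theta dk=\big[(1+O(A))B+O(A)|\Delta_sw_-|\big]\frac{dy}s .$$
The first term has the sign of $s$. By (4.2), the second integrates to $O(\delta A)$.

Apply this to two characteristics $T_1\le T_2$ with $D=T_2-T_1\le10h$, using opposite signs of $s$. Subtract and let $s\to0$. We find that $\Delta w_+$ changes by at most $C\delta A$ between good points not separated by $Z$.

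Furthermore,
$$D'=\Delta(1/c)=-a(\Delta w_++\Delta w_-),$$
with $a$ between positive constants. By (4.2), $\int|\Delta w_-|\,dy\le C\delta h$.

*Step 2.* Fix a small $\eta$ depending on $\mathcal K$, and let $\delta\ll\eta$. Follow forward an increment $\Delta w_+>\eta A$ with lag at most $5h$. By Step 1 it loses at most $\eta A/2$ in size, and its lag grows by at most $h$.

Unless it first reaches $Z$, the lag vanishes within a distance $Ch/(\eta A)=Cd/(\eta M)$. Continuing the two curves together to a good point would then give $\Delta w_+=0$, which is impossible. So the increment does reach $Z$ within that distance. The same holds for $w_-$, and backward in time for increments below $-\eta A$.

Thus near a line of $Z$, incoming increments are at least $-\eta A$ and outgoing ones are at most $\eta A$. By (6.1), all four increments of the traces have modulus at most $3\eta A$, for almost all pairs of times with lag at most $5h$.

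*Step 3.* One of the two increments $\Delta w_\pm$ originally chosen exceeds $7\eta A$ in modulus. By time reversal assume it is positive, and follow it to $y_0\in Z$. At good points $y\to y_0$ we find incoming increments above $6\eta A$, between times tending to some $t_1'\le t_2'\le t_1'+2h$.

Enlarge these time intervals to a fixed, slightly larger one. By Step 2 the increments stay above $4\eta A$. Passing to the traces contradicts the bound $3\eta A$. $\square$

### 6.2 Upper bounds

In Sections 6.2 to 6.5, $U$ is a solution on $[t_0,T)$ with $T<\infty$, $\kappa=\kappa(y)$ and $U(t_0)\in BV$. On each shorter strip, $u$ and $\log p$ are assumed bounded and Lipschitz.

Given $\varepsilon>0$, choose a finite set $Z$ and $\ell>0$ such that each interval of length $4\ell$ contains at most one point of $Z$, and $k$ has variation at most $\varepsilon$ on the rest of that interval.

Along the characteristics $dy=\pm c\,dt$,
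$$dw_\pm=p^\theta dk,\qquad dp=c\,\partial_tw_\mp\,dt.\tag{6.2}$$
Let $J$ be the derivative of the flow $t=T(y)$ with respect to its initial time. Differentiating the integral equations gives, along almost every characteristic,
$$d(J\partial_tw_\pm)=J\,\partial_t(p^\theta)\,dk,\qquad d\log(Jp^{\nu/2})=-\frac{\nu c}{2p}\partial_tw_\pm\,dt.\tag{6.3}$$
Integrated inequalities for $u,p$ extend to all characteristics by continuity.

**Lemma 6.2.** *On $[t_0,T)$ the functions $u$ and $p^\theta$ are bounded and have uniformly bounded variation on horizontal and vertical lines.*

*Proof.* Consider a backward characteristic triangle of height $s$ and width $w$, and let $e=\int E\,|dy|$ over its two sides. Since $c\le CE^n$ with $n=\nu/(2\theta)$, Jensen's inequality gives
$$2s=\int|dy|/c\ge w^{1+n}/(Ce^n).$$
Also $|pu|/c\le\sqrt\theta\,E$. So energy conservation bounds $e$ by a multiple of the energy on the base.

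For a base at time $t_0$ this gives $e\le Cw$, and hence $w,e\le C$. For smaller triangles with the same vertex it follows that $w^{1+n}\le Cs$. Fix $s$ so that $w\le\ell$.

In such a triangle, follow an invariant back to the base or to $Z$. At $Z$ the outgoing invariants are bounded linear combinations of the incoming ones, which can be followed to the base. By (6.2),
$$\sup|w_\pm|\le C\sup_{\rm base}|w_\pm|+C\varepsilon\sup|w_\pm|.$$
For small $\varepsilon$, finitely many time steps bound $u$, $p$ and $c$.

Now take a trapezoid of width at most $4\ell$ whose sides move inward faster than $c$. Put $f=|\partial_tw_+|+|\partial_tw_-|$. The integral $V=\int f/c\,dy$ over a horizontal section is comparable to the variation of $(u,p^\theta)$ there. Let $F=\sup_y\int f\,dt$.

Integrate the first identity in (6.3) over the characteristics, first for the incoming and then for the outgoing invariants. This gives $F+V\le CV_{\rm base}+C\varepsilon F$, and so
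$$F+V\le CV_{\rm base}.\tag{6.4}$$
Sum over trapezoids with bounded overlap and iterate in time. $\square$

### 6.3 Riccati estimates

Following Lax [20], put $R_\pm=p^{-\nu/2}\partial_tw_\pm$. Let $\omega=\frac32\nu-1=\frac{3-\gamma}{4\gamma}>0$. By (6.3),
$$dR_\pm=aR_\pm^2\,dt+O(|R_+|+|R_-|)\,|dk|,\qquad a\ge p^\omega/C.\tag{6.5}$$
In this and the next subsection, $C$ depends only on $\gamma$ and the bounds of $\kappa$.

Move $t_0$ so close to $T$ that characteristics travel less than $\ell$. Suppose $p\ge p_*$ on $[t_0,t_1]$, where $t_1<T$. Let
$$M=\sup_{t\le t_1}(t_1-t)|R_\pm|,\qquad M_0=(T-t_0)\sup|R_\pm(t_0)|.$$
Along a characteristic avoiding $Z$, the last term of (6.5) has integral at most $C\varepsilon M/(t_1-t)$ up to time $(t+t_1)/2$. Subtract that integral from $R$ and compare with the Riccati equation. We obtain
$$\begin{aligned}(t_1-t)R(t)&\ge-M_0-C\varepsilon M&&\text{if it avoids $Z$ on }(t_0,t),\\(t_1-t)R(t)&\ge-Cp_*^{-\omega}\tfrac{t_1-t}{t-t'}-C\varepsilon M&&\text{if it avoids $Z$ on }(t',t),\\(t_1-t)R(t)&\le Cp_*^{-\omega}+C\varepsilon M&&\text{if it avoids $Z$ on }(t,\tfrac{t+t_1}2).\end{aligned}\tag{6.6}$$

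At a line of $Z$, the first bound applies to the incoming values and the third to the outgoing ones. The time derivative of (6.1) then bounds all four values on both sides. The remaining cases follow by going along the characteristic to $Z$, since $aR^2\ge0$. Thus $M\le C(M_0+p_*^{-\omega}+\varepsilon M)$. For small $\varepsilon$,
$$M\le C(M_0+p_*^{-\omega}).\tag{6.7}$$

### 6.4 Absence of vacuum

For a point $P=(t_P,y_P)$, let $D_s$ be the characteristic diamond with top $P$ and bottom $(t_P-s,y_P)$. Its axis is the line $y=y_P$.

**Lemma 6.3.** *There is $C_1$ such that for each $A\ge1$ some $\eta>0$ has the following property. Suppose $p(P)\le Ap_*$ and $p\ge p_*$ in $D_{s_0}$. Suppose also that in $D_{s_0}$ the variation of $k$ off the axis is at most $\eta$, and that the invariants incoming to the axis satisfy $(t_P-t)R\ge-\eta p_*^{-\omega}$. Then $p\le C_1Ap_*$ in $D_{s_0}$.*

*Proof.* By continuity in $s$, it suffices to prove the bound in $D_s$ assuming $p\le2C_1Ap_*$ there. All speeds in $D_s$ are then comparable. So its two lower sides lie in $t_P-t\ge s/C_A$.

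Put $e=C_A\eta p_*^\theta$. Along the lower left side, $dw_+=2p^{\nu/2}R_+\,dt+p^\theta dk$. Since $\nu/2-\omega=\theta$, the invariant $w_+$ is nondecreasing there up to an error $O(e)$. The same holds for $w_-$ on the lower right side.

By (6.2), the two incoming values $\alpha_\pm(t)$ on the axis are also nondecreasing up to $O(e)$. By (6.1), the values of $p^\theta$ on the axis and the oscillations of $\alpha_\pm$ are all at most $Cp(P)^\theta+Ce$.

Take a point in the left half of $D_s$. Its two characteristics meet the axis at times $t'\le t''$, and (6.2) gives
$$2kp^\theta=\alpha_+(t'')-\alpha_+(t')+2k(y_P-)\,p(t',y_P)^\theta+O(e).$$
The right half is symmetric. Hence $p^\theta\le C(Ap_*)^\theta+Ce$ in $D_s$. Choose $C_1$ large and then $\eta$ small. $\square$

**Proposition 6.4.** $\inf_{[t_0,T)\times\mathbb R}p>0$.

*Proof.* We will choose a small $\lambda$ and then a small $\varepsilon$, depending only on $\gamma$ and the bounds of $\kappa$. These fix $Z,\ell,t_0$ and $M_0$.

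If the claim fails, there are arbitrarily small $p_*$ and points $P=(t_1,y_P)$, with $y_P\notin Z$, such that $p(P)\le2p_*$ and $p\ge p_*$ up to time $t_1$. We may assume $M_0\le\varepsilon p_*^{-\omega}$. By (6.6) and (6.7), along characteristics whose past avoids $Z$,
$$(t_1-t)R\ge-C\varepsilon p_*^{-\omega}.\tag{6.8}$$

If the backward triangle of $P$ avoids $Z$, Lemma 6.3 gives $p(t_0,y_P)\le2C_1p_*$. This is false for small $p_*$.

Otherwise a side of the triangle meets $y_0\in Z$ at a point $P'$, at time $t_1-d$. In $D_{\lambda d}$ both families have avoided $Z$ since that time. By (6.6), they satisfy $(t_1-t)R\ge-C(\lambda+\varepsilon)p_*^{-\omega}$ there. Lemma 6.3 gives $p\le2C_1p_*$ in $D_{\lambda d}$. In particular this holds at its lateral vertex on the side $P'P$, whose time is at most $t_1-\lambda d/C$.

Along $P'P$, (6.2) gives $d(p^{-\omega})\le C\max(-R,0)\,dt$. Here $R$ belongs to the family incoming to $y_0$, so (6.8) applies. Integrating from $P'$ to the lateral vertex,
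$$p(P')^{-\omega}\ge(2C_1p_*)^{-\omega}-C\varepsilon\log(C/\lambda)\,p_*^{-\omega}\ge\tfrac12(2C_1p_*)^{-\omega}.$$
Now apply Lemma 6.3 at $P'$, with axis $y_0$ and $A=2^{1+1/\omega}C_1$, again using (6.8). It gives $p(t_0,y_0)\le C_1Ap_*$, which is false for small $p_*$. $\square$

### 6.5 The final profile

By Lemma 6.2 and Proposition 6.4, $U(t)$ converges in $L^1$ as $t\uparrow T$ to a profile $U(T)$ satisfying (3.2).

**Lemma 6.5.** *Every jump of $(u,p)(T)$ is dissipative. If there is no such jump, the variation of $(u,p)(t)$ on intervals of length $l$ tends to zero as $l\to0$ and $t\uparrow T$, uniformly in the interval.*

*Proof.* Let $L\ge\sup c$ and fix $y_0$. Letting $t_1\uparrow T$ in (6.7) gives $|R_\pm|\le C/(T-t)$. The variation of $k$ on punctured neighbourhoods of $y_0$ tends to zero. So by (6.5), the incoming families satisfy $R\ge-o(1)/s$ at time $T-s$ on $|y-y_0|\le3Ls$. Their negative parts therefore have integral $o(1)$ on this segment.

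The outgoing families have variation $o(1)$ on the segment. Indeed, they left the line $y=y_0$ after time $T-Cs$, and the variation on that line is finite.

Let $u^\circ,p^\circ$ be the limits on the line as $t\uparrow T$. By (6.2), the outgoing invariants of $U(T,y_0\pm)$ equal their values at $(u^\circ,p^\circ)$.

Let $j_l\ge0$ be the upper limit, as $s\to0$, of $\int|\partial_tw_+|/c\,dy$ over $\{T-s\}\times(y_0-Ls,y_0)$. Along a sequence $s\to0$, we then have
$$w_+\ge w_+^\circ+j_l-o(1)\qquad\text{on }\{T-s\}\times(y_0-3Ls,y_0-Ls).$$
By (6.2), this persists on $(y_0-2Ls,y_0-Ls)$ up to time $T$. Hence $w_+(T,y_0-)\ge w_+^\circ+j_l$. With the analogous quantity $j_r$ on the right,
$$u(T,y_0-)-u(T,y_0+)\ge\tfrac12(j_l+j_r)\ge0.$$

If the left side is positive, the jump is dissipative. If it is zero, all four invariants equal their values at $(u^\circ,p^\circ)$. Then $(u,p)(T)$ is continuous at $y_0$, and $j_l=j_r=0$. In that case (6.4) propagates the small variation up to time $T$ in a neighbourhood of $y_0$. The last assertion follows by compactness, with (6.4) controlling the two tails. $\square$

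### 6.6 Proof of Theorem 3.2

*Sufficiency.* If an entropy solution reaches an admissible profile with a dissipative jump, Theorem 3.3 continues it globally. We may therefore assume that none of the solutions below does so. By Section 2.3 they have no shocks.

Proposition 4.3 gives a local solution from $U_0$. At almost every positive time its velocity and pressure are continuous. Restart from such a time with $\delta$ small. By Lemma 6.1, $(u,p)$ becomes Lipschitz.

Let $T$ be the maximal time of existence with Lipschitz $(u,p)$. It is well defined by the uniqueness in Section 2.3. Suppose $T<\infty$. By Lemma 6.5, $U(T)$ is admissible, so by our assumption $(u,p)(T)$ has no jumps. The same lemma shows that Proposition 4.3 and Lemma 6.1 apply to all profiles $U(t)$ with $t$ near $T$, with the same $\mathcal K,\delta,Z,\ell$. By uniqueness, the solution extends beyond $T$ with Lipschitz $(u,p)$. This contradiction shows that $T=\infty$.

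*Necessity.* Suppose (2.2) fails at $y=0$, and that an entropy solution exists with $p\ge2\delta>0$ for $t\le1$.

Let $\tilde U$ consist of the two centred rarefactions from $U_0(0\pm)$ down to the pressure $\delta$. Since (2.2) fails, $\tilde u$ has an upward jump $j>0$ at $y=0$. Smooth this jump and integrate (2.3) over a trapezoid of height $t$ with sufficiently fast sides. Then remove the smoothing.

As $t\to0$, we have $\kappa\ge\tilde\kappa-o(1)$ in the trapezoid. Hence $\mathfrak e$, the outflow through the sides, and the square bracket in (2.3) are all at least $-o(1)$. Moreover $\tilde v_t\ge0$ has integral $O(t)$, and the initial integral of $\mathfrak e$ is $o(t)$. We obtain $0\le o(t)-j\delta t$, which is impossible. $\square$
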